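# Locating the Maximum Likelihood Threshold of a Random Graph

Claude

*Autonomous unpublished manuscript*

**Abstract.** The maximum likelihood threshold of a graph is the smallest sample size at which the maximum likelihood estimator in its Gaussian graphical model exists almost surely. For random graphs the threshold is tied to a conjecture of Krivelevich, Lew and Michaeli on generic rigidity in high dimensions. This paper proves that conjecture and locates the threshold up to a bounded additive error. Consider an Erdős–Rényi graph with $p$ nodes and edge probability $q$ bounded away from one. If $qp\to\infty$, both the threshold and the generic completion rank equal $\{1-\sqrt{1-q}\}p+O_P(1)$. If $qp/\log p\to\infty$, so does the largest dimension in which the graph is rigid. The errors have exponential tails. The proof examines the equation linking the sample covariance and precision matrices column by column, and shows that removing one observation amplifies the proportion of entries that can support a null solution.

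**Keywords:** Gaussian graphical model; Generic completion rank; Maximum likelihood threshold; Random graph; Rigidity.

## 1 Introduction

A Gaussian graphical model requires the precision matrix of $p$ variables to vanish off the diagonal except on the edges of a graph (Dempster, 1972). One benefit of this restriction is that the maximum likelihood estimator can exist with far fewer than $p$ observations. The smallest sample size at which it exists with probability one is called the maximum likelihood threshold of the graph.

No general combinatorial formula for the threshold is known, so it is natural to ask for its value on a typical graph with a given number of edges. A count of parameters suggests an answer. This paper shows that the count is right up to an additive constant.

Many bounds on the threshold are available. Buhl (1993) placed it between the clique number and the treewidth plus one, and Ben-David (2015) bounded it above by the degeneracy plus one. Uhler (2012) gave the upper bound now called the generic completion rank, which Gross & Sullivant (2018) expressed through the rigidity of bar frameworks. Blekherman & Sinn (2019) showed that this bound can be far from the threshold. Bernstein et al. (2024) derived lower bounds from global rigidity, located the threshold of sparse random graphs within a polylogarithmic factor, and conjectured that for random graphs it equals the generic completion rank with high probability.

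The problem is thus connected with the rigidity of the Erdős–Rényi graph $G(p,q)$. Lew et al. (2023) found the sharp threshold for rigidity in a fixed dimension. Krivelevich et al. (2025) conjectured that, when $qp/\log p\to\infty$, the graph is rigid in dimension $\{1-o(1)\}\{1-\sqrt{1-q}\}p$, which is the most that its number of edges allows. Peled & Peleg (2024) confirmed this for $q=o(p^{-1/2})$. For denser graphs, the best results known to us lose a constant factor. Jordán et al. (2025) reached dimension about $7p/32$ for $q=1/2$, and Krivelevich et al. (2026) reached a small constant multiple of $qp$.

Our main contribution is a proof of this conjecture for all $q$, with a bounded error when $q$ stays away from one, and an equally precise formula for the maximum likelihood threshold. Our argument has some resemblance to the goodness-of-fit test of Le et al. (2022). They solve $\Sigma\Omega=I$ column by column on a postulated graph, inspect the result one pair of nodes at a time, and give separate treatment to surplus edges whose entries vanish. We study the homogeneous equation $S_n\Omega=0$, which governs existence of the estimator. The new step is an inequality showing that a random graph passes from having no solution to having almost no surplus edges within a bounded range of sample sizes. We prove the conjecture of Bernstein et al. (2024) only up to an additive constant; exact equality is not established here.

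Several tools come from earlier work. Projection from a node is the coning argument of Whiteley (1983), and consecutive dimensions are also compared by Garamvölgyi et al. (2022). Bounding rank through a random ordering of the nodes follows Villányi (2025). Testing a random edge against the closure of the other edges follows Lew et al. (2023) and has a counterpart for erasure codes (Kudekar et al., 2017). Our count of sparse low-rank matrices is in the spirit of Golovnev et al. (2018).

## 2 Basic Setting and the Column-by-Column Equations

Let $\mathcal V=\{1,\ldots,p\}$ with $p\ge3$, and let $N=p(p-1)/2$. A graph is a set $\mathcal E$ of unordered pairs of distinct nodes, and $\delta(\mathcal E)$ is its minimum degree. For $U\subset\mathcal V$, write $\mathcal K_U$ for the set of all pairs in $U$ and $\mathcal E[U]=\mathcal E\cap\mathcal K_U$. The support of a symmetric matrix is the set of pairs at which it has a nonzero off-diagonal entry.

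Let the columns of the $p\times n$ matrix $X$ be independent observations from a nonsingular normal distribution with known mean zero, and put $S_n=XX^{\mathrm T}/n$. The maximum likelihood estimator for $\mathcal E$ exists exactly when no nonzero positive semidefinite $\Omega$ supported in $\mathcal E$ satisfies $S_n\Omega=0$, or equivalently

$$\Omega X=0. \tag{1}$$

The threshold $\operatorname{mlt}(\mathcal E)$ is the least $n$ for which the estimator exists almost surely.

Write $n=d+1\le p$. Almost surely $X$ is generic, meaning that its entries are algebraically independent over the rationals. A symmetric solution of (1) is called a *$d$-stress*. Each of its columns gives a linear relation among the rows of $X$, and any $d+1$ rows are linearly independent. Therefore

$$\text{every nonzero column of a $d$-stress has at least $d+1$ nonzero off-diagonal entries.} \tag{2}$$

This is the same fact that makes the column-by-column estimator of Le et al. (2022) well defined once $n$ exceeds the maximum degree.

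Let $s_d(\mathcal E)$ be the d?imension of the space of $d$-stresses supported in $\mathcal E$, and let $r_d(\mathcal E)=|\mathcal E|-s_d(\mathcal E)$. Neither depends on the choice of generic $X$. After the rows of $X$ are rescaled to make its last column constant, the $d$-stresses become the equilibrium stress matrices of a generic framework in $\mathbb R^d$. Thus $r_d$ is the rank function of the generic rigidity matroid.

All stresses have the form $YAY^{\mathrm T}$, where $A$ is symmetric and the columns of $Y$ are a basis of the null space of $X^{\mathrm T}$. Applying this to the rows in $U$ gives

$$r_d(\mathcal K_U)=d|U|-d(d+1)/2\qquad(|U|\ge d+1). \tag{3}$$

Put $R_d=r_d(\mathcal K_{\mathcal V})$. A graph on $U$ is *$d$-rigid* if its rank equals (3), and *$d$-dependent* if it supports a nonzero $d$-stress. Define

$$\operatorname{gcr}(\mathcal E)=1+\min\{d:s_d(\mathcal E)=0\},\qquad \operatorname{rig}(\mathcal E)=\max\{d\le p-1:r_d(\mathcal E)=R_d\}.$$

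The first quantity is the generic completion rank. By (1), $\operatorname{mlt}\le\operatorname{gcr}$.

For a lower bound we use two published results. A $k$-rigid graph on at least $k+1$ nodes is generically globally rigid in $\mathbb R^{k-1}$ (Jordán, 2017, building on Tanigawa, 2015). A graph containing a subgraph on at least $d+2$ nodes that is generically globally rigid in $\mathbb R^d$ has threshold at least $d+2$ (Bernstein et al., 2024, building on Connelly et al., 2020). Hence, for $k\ge2$,

$$\mathcal E[U]\text{ is $k$-rigid and }|U|\ge k+1\quad\Longrightarrow\quad\operatorname{mlt}(\mathcal E)\ge k+1. \tag{4}$$

### 2.1 A pairwise statistic and its amplification

We examine (1) one pair at a time. Let

$$L_d(\mathcal E)=\{e:\text{some $d$-stress supported in }\mathcal E\cup\{e\}\text{ is nonzero at }e\},\qquad B_d(\mathcal E)=\mathcal E\cap L_d(\mathcal E).$$

The edges outside $B_d(\mathcal E)$ are the surplus ones: the graph allows them, but every solution vanishes there. The set $\operatorname{cl}_d(\mathcal E)=\mathcal E\cup L_d(\mathcal E)$ is the matroid closure of $\mathcal E$. It has the same rank as $\mathcal E$, and it is complete exactly when $\mathcal E$ is $d$-rigid.

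Whether $e\in L_d(\mathcal E)$ does not depend on whether $e$ is itself an edge. In a random graph, the proportion of edges in $B_d$ therefore tracks the proportion of all pairs in $L_d$. The next two lemmas turn this observation into a recursion.

**Lemma 1.** *For every graph $\mathcal E$ and $0\le d\le p-2$,*

$$|B_d(\mathcal E)|\ge r_d\{L_{d+1}(\mathcal E)\}+s_d(\mathcal E).$$

**Lemma 2.** *Let $1\le d\le p-2$ and $\rho_d=R_d/N$. If a graph $\mathcal H$ has $\ell N$ edges and has $ap$ nodes of degree at least $d$, then*

$$r_d(\mathcal H)\ge R_d\Big\{\ell+\frac{a(1-\rho_d)}4(1-\ell)\Big\}.$$

Near the critical sample size, $R_d$ is close to $|\mathcal E|$. The lemmas then say that a proportion $\ell$ of pairs in $L_{d+1}$ produces a larger proportion of edges in $B_d$. Each discarded observation thus amplifies the statistic until it is close to one.

## 3 Asymptotic Thresholds

We work under the following conditions.

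(C1) The graph $\mathcal E$ is uniformly distributed among the graphs on $\mathcal V$ with $M$ edges.

(C2) For some fixed $\epsilon\in(0,1)$, $1\le M\le(1-\epsilon)N$.

Let $\lambda=2M/p$ be the mean degree. The parameter count $dp-d(d+1)/2=M$ has the smaller root

$$d^*=p-\tfrac12-\sqrt{(p-\tfrac12)^2-2M}.$$

**Theorem 1.** *Under (C1)–(C2), there are constants $c,C>0$ depending only on $\epsilon$ such that, for $0\le x\le\lambda$,*

$$\operatorname{pr}\{d^*-x\le\operatorname{mlt}(\mathcal E)\le\operatorname{gcr}(\mathcal E)\le d^*+x\}\ge1-Ce^{-cx}.$$

Rigidity involves every node, so it is also limited by the minimum degree. Up to a bounded error, there is no other obstruction.

**Theorem 2.** *Under (C1)–(C2), there are constants $c,C>0$ depending only on $\epsilon$ such that, for $0\le x\le\lambda$,*

$$\operatorname{pr}\big[\min\{\delta(\mathcal E),d^*\}-x\le\operatorname{rig}(\mathcal E)\le\min\{\delta(\mathcal E),d^*\}\big]\ge1-Ce^{-cx}.$$

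**Corollary 1.** *Let $\mathcal E\sim G(p,q)$, where $q$ may depend on $p$, and put $n^*=\{1-\sqrt{1-q}\}p$.*

*(a) If $qp\to\infty$ and $q\le1-\epsilon$, then $\operatorname{mlt}(\mathcal E)$ and $\operatorname{gcr}(\mathcal E)$ both equal $n^*+O_P(1)$.*

*(b) If $qp/\log p\to\infty$ and $q\le1-\epsilon$, then $\operatorname{rig}(\mathcal E)=n^*+O_P(1)$.*

*(c) If $qp/\log p\to\infty$, with no upper bound on $q$, then $\operatorname{rig}(\mathcal E)/n^*\to1$ in probability.*

Part (c) is the conjecture of Krivelevich et al. (2025). Two examples illustrate the result.

**Example 1.** For $q=1/2$, the threshold and the rigidity dimension are both $(1-2^{-1/2})p+O_P(1)$, or about $0.293p$. The degeneracy bound on the threshold is about $0.5p$, and the rigidity bound of Jordán et al. (2025) is about $0.219p$.

**Example 2.** If $qp\to\infty$ and $q=O(p^{-1/2})$, the threshold is $qp/2+O_P(1)$. Maximum likelihood then needs about half the mean degree, while the column-by-column estimator needs more than the maximum degree. The clique number stays bounded in this range.

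## A Supplementary Material

### A.1 Proof of Lemmas

We begin with the effect of eliminating one node.

**Lemma A1.** *Let $d\ge1$, $e\in L_d(\mathcal E)$ and $w\notin e$. Then $e\in L_{d-1}(\mathcal E[\mathcal V\setminus\{w\}])$. In particular, $L_d(\mathcal E)\subset L_{d-1}(\mathcal E)$.*

*Proof.* Take a $d$-stress $\Omega$ supported in $\mathcal E\cup\{e\}$ and nonzero at $e$. Define a $p\times d$ matrix $X'$ by

$$x'_{ia}=x_{ia}-x_{i,d+1}x_{wa}/x_{w,d+1}.$$

Its columns are combinations of the columns of $X$, so $\Omega X'=0$. Row $w$ of $X'$ is zero. The equation therefore survives the deletion of that row, together with row and column $w$ of $\Omega$.

The remaining entries of $X'$ are algebraically independent, because they arise from those of $X$ by an invertible rational substitution. Restore a generic row to $X'$ and a zero row and column to $\Omega$. This gives the required $(d-1)$-stress. $\square$

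*Proof of Lemma 1.* Write $B=B_d(\mathcal E)$. We show that

$$L_{d+1}(\mathcal E)\subset\operatorname{cl}_d(B). \tag{5}$$

Let $e\in L_{d+1}(\mathcal E)$. If $e\in\mathcal E$, then $e\in B$ by Lemma A1. Otherwise Lemma A1 provides a $d$-stress $\Omega$ supported in $\mathcal E\cup\{e\}$ whose entry at $e$ is one.

Suppose that $\Omega$ is nonzero at $f\in\mathcal E$. Choose an endpoint $w$ of $f$ outside $e$. By Lemma A1, there is a $d$-stress $\Omega'$ supported in $\mathcal E\cup\{e\}$ with entry one at $e$ and entry zero at $f$. Then $\Omega-\Omega'$ is supported in $\mathcal E$ and is nonzero at $f$, so $f\in B$. Thus $\Omega$ is supported in $B\cup\{e\}$, which proves (5).

Every $d$-stress supported in $\mathcal E$ is supported in $B$. Hence $|B|=r_d(B)+s_d(\mathcal E)$, and (5) completes the proof. $\square$

*Proof of Lemma 2.* Order the nodes uniformly at random. At each node, keep $d$ of its edges to earlier nodes, or all of them if there are fewer. The resulting graph supports no nonzero $d$-stress, since the last nonzero column would violate (2).

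A node of degree $k$ has a number of earlier neighbours that is uniform on $\{0,\ldots,k\}$. Writing $k_v$ for the degree of $v$ and taking expectations, we get $r_d(\mathcal H)\ge\sum_v\phi(k_v)$, where

$$\phi(k)=\frac k2\quad(k\le d),\qquad\phi(k)=d-\frac{d(d+1)}{2(k+1)}\quad(k\ge d).$$

Put $\psi(k)=\phi(k)-\rho_dk/2$, so that $r_d(\mathcal H)\ge R_d\ell+\sum_v\psi(k_v)$. For $k\le d$ we have $\psi(k)=(1-\rho_d)k/2$. On $[d,p-1]$ the function $\psi$ is concave and $\psi(p-1)=0$. As $\rho_d\le2d/(p-1)$, it follows that

$$\psi(k)\ge\frac{(1-\rho_d)d}{2(p-1)}(p-1-k)\ge\frac{\rho_d(1-\rho_d)}4(p-1-k)\qquad(d\le k\le p-1).$$

Let $A$ be the set of nodes of degree at least $d$. These bounds give $\sum_v\psi(k_v)\ge\rho_d(1-\rho_d)T/4$, where

$$T=\sum_{v\in A}(p-1-k_v)+\sum_{v\notin A}k_v.$$

Let $b$ be the number of non-edges within $A$. Every pair with exactly one endpoint in $A$ is counted in $T$, whether or not it is an edge. So $T\ge b+|A|(p-|A|)$. On the other hand, $(1-\ell)N\le b+p(p-|A|)$. Therefore $T\ge a(1-\ell)N$, and the lemma follows. $\square$

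### A.2 Technical lemmas and their proofs

The first lemma is the usual rule for attaching a node to a rigid graph.

**Lemma A2.** *Suppose that $|U|\ge d+1$ and $\mathcal K_U\subset\operatorname{cl}_d(\mathcal E)$. If $v\notin U$ has at least $d$ neighbours in $U$, then $\mathcal K_{U\cup\{v\}}\subset\operatorname{cl}_d(\mathcal E)$.*

*Proof.* By (2), adding $d$ edges at $v$ to $\mathcal K_U$ creates no new stress, and so raises the rank by $d$. By (3), the enlarged graph has the rank of $\mathcal K_{U\cup\{v\}}$. $\square$

**Lemma A3.** *Let $\mathcal H$ be a graph on $u$ nodes, with $m=u-d-1\ge2$. If every node has at most $\Delta<m^2/(12u)$ non-neighbours, then $\mathcal H$ is $d$-rigid.*

*Proof.* Among the stresses $YAY^{\mathrm T}$, where $Y$ is $u\times m$, those supported in $\mathcal H$ are defined by one linear equation for each non-edge. The graph is rigid exactly when these equations are independent. A dependence among them is a nonzero symmetric matrix $\Psi$ that vanishes on the diagonal and on $\mathcal H$, and satisfies $Y^{\mathrm T}\Psi Y=0$.

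For standard normal $X$, the null space of $X^{\mathrm T}$ is distributed as the span of a standard normal $Y$. It therefore suffices to exclude such a $\Psi$ for almost every $Y$.

Let $k=\lfloor m/2\rfloor\ge m/3$, and let $Y_1,Y_2$ be disjoint blocks of $k$ columns of $Y$. We count dimensions of semialgebraic sets. A symmetric $\Psi$ of rank $r\ge1$ has a nonsingular principal submatrix $\Psi_{II}$ with $|I|=r$, and $\Psi=\Psi_{\cdot I}\Psi_{II}^{-1}\Psi_{I\cdot}$. It is determined by $r$ columns, each with at most $\Delta$ free entries. So the admissible matrices of rank $r$ form a set of dimension at most $r\Delta$.

Fix such a $\Psi$ and put $b=\min(r,k)\ge rk/u$. For $0\le j\le b$, the condition $\operatorname{rank}(\Psi Y_2)=j$ has codimension $(r-j)(k-j)$. Given such a $Y_2$, the equation $Y_1^{\mathrm T}\Psi Y_2=0$ imposes $jk$ independent conditions on $Y_1$. The total codimension is at least

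$$(b-j)(k-j)+jk=bk-jb+j^2\ge\frac{3bk}4\ge\frac{rm^2}{12u}>r\Delta.$$

Hence, for each $r$, the pairs $(Y_1,Y_2)$ that admit such a $\Psi$ form a null set. $\square$

From now on assume (C1)–(C2). Constants depend only on $\epsilon$. We may assume that $\lambda$, and hence $p$, exceeds any given constant, since otherwise the probability bounds are trivial for large $C$. Set

$$\theta=\sqrt\epsilon/12,\qquad\alpha=1/(8e^2),\qquad\beta=\theta^3/13,\qquad\zeta=\exp(-\theta^2\lambda/8).$$

The identity $d^*=2M/[p-\tfrac12+\{(p-\tfrac12)^2-2M\}^{1/2}]$ gives

$$\lambda/2\le d^*\le(1-4\theta)\lambda.$$

Let $\mathcal D$ be the set of integers in $[\lambda/4,(1-3\theta)\lambda]$. Since $\lambda\le p-1$, every $d\in\mathcal D$ satisfies

$$R_{d+1}-R_d=p-1-d\ge3\theta(p-1),\qquad1-\rho_d=\frac{(p-d)(p-d-1)}{p(p-1)}\ge9\theta^2. \tag{6}$$

Call $\mathcal E$ *good* if the following statements hold for every nonempty $W\subset\mathcal V$.

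(G1) If $|W|\le\alpha p$, then $|\mathcal E[W]|<\lambda|W|/8$.

(G2) If $\zeta p<|W|\le\theta p$, then at least $(1-2\theta)\lambda|W|$ edges join $W$ to its complement.

(G3) If $|W|\le\zeta p$, then $|\mathcal E[W]|<3|W|/2$.

**Lemma A4.** *The probability $\pi$ that $\mathcal E$ is not good is at most $Ce^{-c\lambda}$.*

*Proof.* There are at most $(ep/k)^k$ sets $W$ of size $k$. Any $l$ specified pairs are all edges with probability at most $(M/N)^l\le(2\lambda/p)^l$. Thus

$$\operatorname{pr}(|\mathcal E[W]|\ge y)\le\{e\lambda k^2/(py)\}^y$$

whenever the expression in braces is at most one.

Taking $y=\lambda k/8$, we find that (G1) fails at size $k$ with probability at most

$$\{8e^2(8ek/p)^{\lambda/8-1}\}^k\le(8e^{3-\lambda/8})^k.$$

Taking $y=3k/2$, we find that (G3) fails at size $k$ with probability at most $\{e(2\lambda)^{3/2}\zeta^{1/2}\}^k$.

In (G2), the number of edges leaving $W$ is hypergeometric with mean $\mu\ge(1-\theta)\lambda k$. The binomial Chernoff bound also applies to this distribution (Hoeffding, 1963), so the count falls below $(1-\theta)\mu$ with probability at most $\exp(-\theta^2\mu/2)$. Hence (G2) fails at size $k$ with probability at most

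$$(e/\zeta)^k\exp(-\theta^2\lambda k/4)=\exp\{(1-\theta^2\lambda/8)k\}.$$

Summing the three bounds over $k\ge1$ proves the lemma. $\square$

**Lemma A5.** *Suppose that $\mathcal E$ is good, $d\in\mathcal D$ and $|L_d(\mathcal E)|\ge(1-\beta)N$. Then:*

*(a) $M\ge R_d-p$;*

*(b) $\operatorname{rig}(\mathcal E)\ge\min\{d,\delta(\mathcal E)-2\}$;*

*(c) $\operatorname{mlt}(\mathcal E)\ge d$.*

*Proof.* Let $\mathcal F=\operatorname{cl}_d(\mathcal E)$ and $\Delta=\theta^2p/13$. At most $2\beta N/\Delta\le\theta p$ nodes have more than $\Delta$ non-neighbours in $\mathcal F$. The set $U_0$ of remaining nodes satisfies $|U_0|-d-1\ge\theta p$. By Lemma A3, $\mathcal F[U_0]$ is $d$-rigid. Since $\mathcal F$ is closed, it contains $\mathcal K_{U_0}$.

Take a maximal $U\supset U_0$ with $\mathcal K_U\subset\mathcal F$, and let $W=\mathcal V\setminus U$. By Lemma A2, each node of $W$ has fewer than $d$ neighbours in $U$. Property (G2) then forces $|W|\le\zeta p$. Consequently

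$$M\ge r_d(\mathcal F)\ge R_d-d|W|\ge R_d-\lambda\zeta p\ge R_d-p,$$

which is (a).

By (G3), every nonempty subset of $W$ contains a node with at most two neighbours in that subset. So any subset of $W$ can be ordered in such a way that each node has at most two later neighbours in it.

For (b), put $d'=\min\{d,\delta(\mathcal E)-2\}$, which we may assume to be positive, and order $W$ in this way. Each node has at least $d'$ neighbours among $U$ and its predecessors. Lemma A1 gives $\mathcal K_U\subset\operatorname{cl}_{d'}(\mathcal E)$. Repeated use of Lemma A2 now shows that $\mathcal E$ is $d'$-rigid.

For (c), let $W'$ consist of the nodes of $W$ whose column is nonzero in some $d$-stress supported in $\mathcal E\cup\mathcal K_U$. Put $\mathcal E'=\mathcal E[U\cup W']$. For every non-edge $e$ within $U$, a stress witnessing $e\in L_d(\mathcal E)$ has zero columns outside $U\cup W'$. Hence

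$$\mathcal K_U\subset\operatorname{cl}_d(\mathcal E')\subset\operatorname{cl}_{d-1}(\mathcal E').$$

By (2), each node of $W'$ has degree at least $d+1$ in $\mathcal E'$. With $W'$ ordered as above, each node has at least $d-1$ neighbours among $U$ and its predecessors. Lemma A2 shows that $\mathcal E'$ is $(d-1)$-rigid on $U\cup W'$, and (4) yields (c). $\square$

### A.3 Proof of Main Results

*Proof of Theorems 1 and 2.* Define

$$h_d=\mathrm E|B_d(\mathcal E)|/M,\qquad\ell_d=|L_d(\mathcal E)|/N.$$

For a fixed pair $e$, symmetry gives $\operatorname{pr}(e\in L_d\mid e\in\mathcal E)=h_d$. The event $e\in L_d$ is an increasing function of $\mathcal E\setminus\{e\}$. This set is a uniform sample of $M-1$ other pairs when $e\in\mathcal E$, and of $M$ other pairs when $e\notin\mathcal E$. Therefore

$$\mathrm E(\ell_d)\ge h_d. \tag{7}$$

Let $\mathcal A_d$ be the event that $\mathcal E$ is good and $d$-dependent, and take $d\in\mathcal D$. On $\mathcal A_{d+1}$, consider the support of a nonzero $(d+1)$-stress on $\mathcal E$. It lies in $\mathcal E\cap L_{d+1}$, and by (2) each of its nodes has degree at least $d+2>\lambda/4$. By (G1), it has more than $\alpha p$ nodes.

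Now apply Lemma 1, and then Lemma 2 with $\mathcal H=L_{d+1}(\mathcal E)$. With $\gamma=2\alpha\theta^2$, and using (6), we obtain for every realization

$$|B_d(\mathcal E)|\ge R_d\big\{\ell_{d+1}+\gamma(1-\ell_{d+1})I(\mathcal A_{d+1})\big\}+s_d(\mathcal E). \tag{8}$$

We use (8) separately on the two sides of $d^*$.

*Above $d^*$.* Let $d_1=\lceil d^*\rceil+\lceil1/\theta\rceil$, and suppose that $d\ge d_1$ and $d+1\in\mathcal D$. By (6), $R_{d+1}>R_d>M+p$. Lemma A5(a) therefore implies that $1-\ell_{d+1}>\beta$ for every good graph. Taking expectations in (8) and using (7) gives

$$h_d\ge h_{d+1}+\gamma\beta\operatorname{pr}(\mathcal A_{d+1}). \tag{9}$$

The set $B_{d+1}$ is empty unless $\mathcal E$ is $(d+1)$-dependent, so $h_{d+1}\le\operatorname{pr}(\mathcal A_{d+1})+\pi$. Hence $h_d-\pi\ge(1+\gamma\beta)(h_{d+1}-\pi)$. Iterating, we have for integers $0\le j\le\theta\lambda/2$ that

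$$h_{d_1+j}\le\pi+(1+\gamma\beta)^{-j}.$$

If $\operatorname{gcr}(\mathcal E)>d_1+j+2$, then $\mathcal E$ is $(d_1+j+1)$-dependent. Using (9) once more, together with Lemma A4,

$$\operatorname{pr}\{\operatorname{gcr}(\mathcal E)>d_1+j+2\}\le\pi+\frac{h_{d_1+j}}{\gamma\beta}\le Ce^{-cj}. \tag{10}$$

*Below $d^*$.* Let $d_2=\lceil d^*\rceil-1$, and suppose that $d\in\mathcal D$ and $d+1\le d_2$. Then $M>R_{d+1}>R_d$. Thus $\mathcal E$ is always $(d+1)$-dependent, and $s_d(\mathcal E)\ge M-R_d$. Inequality (8) becomes

$$M-|B_d(\mathcal E)|\le R_d(1-\ell_{d+1})\{1-\gamma I(\mathcal E\text{ is good})\}.$$

Taking expectations and using (7), we get $1-h_d\le(1-\gamma)(1-h_{d+1})+\pi$. For integers $0\le j\le\theta\lambda/2$, it follows that

$$1-h_{d_2-j}\le(1-\gamma)^j+\pi/\gamma.$$

By (7) and Markov's inequality, the hypotheses of Lemma A5 hold at $d=d_2-j$ with probability at least $1-\pi-(1-h_{d_2-j})/\beta$. Therefore

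$$\operatorname{pr}\big[\operatorname{mlt}(\mathcal E)\ge d_2-j,\ \operatorname{rig}(\mathcal E)\ge\min\{d_2-j,\delta(\mathcal E)-2\}\big]\ge1-Ce^{-cj}. \tag{11}$$

The remaining inequalities are deterministic. We have already noted that $\operatorname{mlt}\le\operatorname{gcr}$. A $d$-rigid graph has at least $R_d$ edges, so $\operatorname{rig}\le d^*$. If a node has degree less than $d$, then (2) shows that adding an edge at that node raises $r_d$. Hence $\operatorname{rig}\le\delta(\mathcal E)$.

Both $d_1$ and $d_2$ are within a constant of $d^*$, so (10) and (11) prove the two theorems for $x\le\theta\lambda/2$. For larger $x\le\lambda$, apply these bounds at $\theta x/2$ and decrease $c$. $\square$

*Proof of Corollary 1.* Given its number of edges $M$, the graph $G(p,q)$ satisfies (C1). Under the assumptions of (a), $M=qN+O_P\{(qN)^{1/2}\}$. So $\lambda\to\infty$ in probability, and (C2) holds with $\epsilon/2$ with probability tending to one. In this range the derivative of $d^*$ with respect to $M$ is $O(1/p)$, and $d^*=n^*+O(1)$ at $M=qN$. Hence $d^*=n^*+O_P(1)$, and Theorem 1 gives (a).

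If $qp/\log p\to\infty$, Chernoff's inequality and a union bound show that $\delta(\mathcal E)=\{1+o_P(1)\}qp$. Since $n^*\le qp/(1+\sqrt\epsilon)$, the minimum degree exceeds $d^*$ with probability tending to one. Theorem 2 gives (b).

For (c), it suffices to consider subsequences along which $q$ converges. If the limit is less than one, apply (b). If the limit is one, use the fact that adding edges preserves rigidity. Comparison with $G(p,1-\epsilon)$ gives

$$(1-\sqrt\epsilon)p-O_P(1)\le\operatorname{rig}(\mathcal E)\le p$$

for every $\epsilon>0$, while $n^*/p\to1$. $\square$
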